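# A deterministic approximation scheme for the number of non-negative integer matrices with arbitrary row and column sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that approximates the number of $m\times n$ contingency tables with given margins within relative error $\epsilon$. It runs in time polynomial in $m$, $n$, $1/\epsilon$ and the logarithm of the total sum. Nothing is assumed about the smoothness or the density of the margins, or about the shape of the table. As a corollary, we obtain such an algorithm for the volume of an arbitrary transportation polytope.

## 1. Introduction and main results

Fix vectors $R=(r_1,\dots,r_m)$ and $C=(c_1,\dots,c_n)$ of positive integers, each with sum $N$. A *contingency table with margins* $(R,C)$ is a non-negative integer matrix whose rows add up to $R$ and whose columns add up to $C$. We write $\#(R,C)$ for the number of these tables. Computing it exactly is #P-hard already for two rows [DKM97], and also for margins written in unary [LM26].

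Barvinok and Hartigan [BH12] found an efficiently computable asymptotic formula for $\#(R,C)$ when the margins are *smooth*. This requires that $m$ and $n$ be comparable, that the density be bounded below, and that the entries of a certain maximum entropy matrix, the *typical matrix*, be comparable. The last condition can fail because of a single row and a single column, and its failure marks a phase transition [DLP20].

For general margins, the known deterministic polynomial time estimates lose a factor at least exponential in $m+n$ [Ba09], [BLP23], [LY26]. A deterministic fully polynomial approximation scheme is known when the number of rows is fixed [G+11]. Randomized schemes were long confined to large margins [DKM97], to a fixed number of rows [CD03], or to quasi-polynomial time and smooth margins [B+10]. A randomized scheme for all margins was found only recently [OA26]; see also [CL26]. We show that randomness is not needed.

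**(1.1) Theorem.** *There is a deterministic algorithm which, given any margins $(R,C)$ and $0<\epsilon<1$, computes $\#(R,C)$ within relative error $\epsilon$ in time polynomial in $m$, $n$, $\ln N$ and $1/\epsilon$.*

**(1.2) Corollary.** *The following quantities can be computed deterministically within relative error $\epsilon$, in time polynomial in $1/\epsilon$ and the binary length of the input:*

1. *the volume of the transportation polytope with any positive rational margins;*
2. *the probability that a uniformly random table with margins $(R,C)$ is entrywise at least a given non-negative integer matrix.*

The degree of the polynomial is large, and we make no claim that the algorithm is practical. We now describe the object that takes over the role of the typical matrix.

### (1.3) The mean field

For sequences $u=(u_l)_{l\ge1}$ and $p=(p_l)_{l\ge1}$, let $\langle u,p\rangle=\sum_l u_lp_l/l$. Define polynomials $h_r(p)$ by
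$$\sum_{r\ge0}h_r(p)z^r=\exp\Big\{\sum_{l\ge1}\frac{p_lz^l}{l}\Big\},\qquad h_r=0\ \text{ for } r<0 .$$
These are the complete symmetric functions expressed through power sums.

A *profile* is a non-negative log-concave sequence $u(0)=1$, $u(1)>0$, $u(2),\dots$ without internal zeros. We put $\tilde u(l)=u(l)/u(1)^l\le1$.

Order the margins so that $r_1\ge\dots\ge r_m$ and $c_1\ge\dots\ge c_n$. Let $K$ be a large absolute constant, and suppose that $m,n>K$. The first $K$ rows and the first $K$ columns are called *heavy*, and the others *light*.

Given profiles $b_1,\dots,b_n$, let $P_l=\sum_kb_k(l)$ and define
$$a_j(l)=\begin{cases}x_j^l,\ \text{ where }x_j>0\text{ solves }\sum_{l\ge1}x_j^lP_l=r_j,&j\le K,\\[2pt] h_{r_j-l}(P)/h_{r_j}(P),&j>K.\end{cases}\tag{1.3.1}$$
A *mean field* is a pair of families $(a_j)$, $(b_k)$ satisfying (1.3.1) together with its transpose. In the transpose we write $Q_l=\sum_ja_j(l)$, and $b_k(l)=y_k^l$ for $k\le K$.

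Let $P^\circ=\sum_{k>K}b_k$ and $Q^\circ=\sum_{j>K}a_j$, and put
$$\mathcal M=e^{-\langle P^\circ,Q^\circ\rangle}\prod_{j>K}h_{r_j}(P)\prod_{k>K}h_{c_k}(Q)\prod_{j\le K}x_j^{-r_j}\prod_{k\le K}y_k^{-c_k}\prod_{j,k\le K}\frac1{1-x_jy_k}.$$
We will compute $\#(R,C)$ with an additive error that is an arbitrarily small multiple of $\mathcal M$. We will also show that $\mathcal M$ exceeds $\#(R,C)$ by at most a polynomial factor.

### (1.4) Sources of the method

We rely on two log-concavity theorems, due to Bender and Canfield [BC96] and to Leake and Mohammadi Yekta [LY26]. Both are stated where they are used.

The scalar product of Section 2 is classical [Ma95]. Section 4 follows the capacity method of Gurvits [Gu08], in the edge-by-edge form used for stable polynomials in [AO17] and [SV19]. Part (2) of Theorem 5.1 is an analogue of the third Lebedev–Milin inequality [Du83]. Lemma 6.3 is the greedy version of Maurey's sampling argument [Jo92]. Sparse superpositions, including those of coherent states, are used in the simulation of quantum systems [B+19], [MA23]. Rescaling large margins by way of the volume is taken from [DKM97] and [BH12].

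## 2. A scalar product representation and the plan of the proof of Theorem 1.1

For a power series $f=\sum_\nu f_\nu p^\nu$ and a polynomial $f'$, let
$$[f,f']=\sum_\nu f_\nu f'_\nu\prod_l l^{\nu_l}\nu_l!.$$
The functions $e_u(p)=e^{\langle u,p\rangle}$ are called *coherent states*. They satisfy $[e_u,f']=f'(u)$.

Let $\hat x_j$ and $\hat y_k$, for $j,k\le K$, be obtained from $x_j$ and $y_k$ by multiplying each by a root of unity of order dividing $(K+1)N+1$. Put
$$X_l=\sum_{j\le K}\hat x_j^l,\quad Y_l=\sum_{k\le K}\hat y_k^l,\quad A(p)=\prod_{j>K}h_{r_j}(p+Y),\quad B(p)=\prod_{k>K}h_{c_k}(p+X).$$

**(2.1) Proposition.** *The number $\#(R,C)$ is the average, over all choices of the roots of unity, of*
$$[A,B]\ \prod_{j\le K}\hat x_j^{-r_j}\prod_{k\le K}\hat y_k^{-c_k}\prod_{j,k\le K}\ \sum_{d=0}^N(\hat x_j\hat y_k)^d .$$

*Proof.* The number $\#(R,C)$ is the coefficient of $s^Rt^C$ in $\prod_{j,k}(1-s_jt_k)^{-1}$. The part of this product over light $j$ and $k$ equals $[e_u,e_v]$, where $u_l=\sum_{j>K}s_j^l$ and $v_l=\sum_{k>K}t_k^l$. We multiply it by the factors with exactly one heavy index and extract the coefficient in the light variables. The result is $[A,B]$.

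The factors with two heavy indices may be truncated at degree $N$. What remains has degree at most $(K+1)N$ in each heavy variable, so the average extracts the required coefficient. ∎

### (2.2) Norms

Let $U$ be a finitely supported non-negative sequence. We consider entire functions of the variables $p_l$ with $P^\circ_lU_l>0$, all other variables being set to $0$. Define
$$\|f\|_U^2=e^{\langle U,P^\circ\rangle}\,\mathbf E|f(p)|^2 ,$$
where the $p_l$ are independent centered complex Gaussian variables with $\mathbf E|p_l|^2=lP^\circ_l/U_l$.

Inner products of coherent states are explicit. In particular,
$$\|e_u\|_U=\exp\Big\{\frac12\sum_l\frac{P^\circ_l}{l}\Big(\frac{|u_l|^2}{U_l}+U_l\Big)\Big\}.\tag{2.2.1}$$
Monomials are orthogonal, and the Cauchy–Schwarz inequality gives
$$\|ff'\|_{U+U'}\le\|f\|_U\|f'\|_{U'},\tag{2.2.2}$$
$$|f(P^\circ w)|\le\|f\|_U\exp\Big\{\frac12\sum_l\frac{P^\circ_lU_l}{l}\big(|w_l|^2-1\big)\Big\},\tag{2.2.3}$$
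$$\big|[f,B]\big|\le e^{-\langle P^\circ,Q^\circ\rangle}\|f\|_{Q^\circ}\|B\|'.\tag{2.2.4}$$
Products of sequences are taken termwise. The norm $\|\cdot\|'$ is obtained from $\|\cdot\|_{Q^\circ}$ by interchanging $P^\circ$ and $Q^\circ$.

If $f$ is written as a sum or an integral of multiples of coherent states, the *cost* of that expression is the sum or the integral of the norms of its terms.

### (2.3) The plan of the proof

The main work is an algorithm whose running time is polynomial in $N$ and $1/\epsilon$. In Section 3 we construct the mean field. In Section 4 we prove that $\#(R,C)\ge\mathcal MN^{-O(K)}$.

The algorithm builds $A$ one factor at a time, as a short sum of coherent states. Cauchy's formula writes each factor as an integral of coherent states. Used directly, it would multiply the cost by a constant for every row, because the integrand oscillates.

In Section 5 we prove two estimates for a single row: a crude bound for this integral, and a sharp bound, with constant $1$, for its value. In Section 6 we observe that the $i$-th light row moves a coherent state only by $O(i^{-1/2})$. The first order effect of these moves can therefore be absorbed into one new state. With the sharp bound, the cost then grows only by a factor $1+O(1/i)$. So the total cost is polynomial, and a sum of polynomial cost can be shortened deterministically.

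In Section 7 we assemble the algorithm and reduce arbitrary $N$ to polynomially bounded $N$.

### (2.4) Notation

The constants implicit in $O$, $\lesssim$, $\gtrsim$ and $\asymp$ are absolute and **do not depend on $K$**. The same holds for the small positive constant $\gamma$, which may vary from line to line. We assume throughout that $K$ is large enough. We write $g(\alpha)=(\alpha+1)\ln(\alpha+1)-\alpha\ln\alpha$.

## 3. Profiles and the mean field

This section is devoted to the following result.

**(3.1) Theorem.** *A mean field exists, and it can be computed to $t$ binary digits in time polynomial in $N$ and $t$. For $i<j$ we have $a_j\lesssim a_i$, and $a_j\le a_i$ if both rows are heavy or both are light. The same holds for the columns. The matrix*
$$\zeta_{jk}=\sum_{l\ge1}a_j(l)b_k(l)$$
*has margins $(R,C)$.*

**(3.2) Lemma.** *Let $u$ be a summable profile with $u(l)\lesssim1$. Let $\alpha=\sum_{l\ge1}u(l)$ and $v=\sum_l lu(l)$. Then $v\asymp\alpha(1+\alpha)$. For $0\le t\le\gamma/(1+\sqrt v)$ and $|\theta|\le\pi$ we have*
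$$\sum_l lu(l)e^{tl}\lesssim v,\qquad \sum_l l(l-1)^2u(l)e^{tl}\lesssim v^2,$$
$$\sum_{l\ge2}l\sqrt{u(l)}\lesssim v,\qquad\sum_{l\ge1}\frac{u(l)}l(1-\cos l\theta)\gtrsim\min\{1,v\theta^2\}.$$

*Proof.* If $u(1)\le1/2$, then $u(l)\le u(1)^l$ and $v\asymp\alpha\asymp u(1)$.

Otherwise, let $l_0$ be the last index with $u(l_0)>1/2$. Then $u(l)\asymp1$ for $l\le l_0$, and $u(l)\le2^{-l/(l_0+1)}$ for $l>l_0$. Hence $\alpha\asymp l_0$ and $v\asymp l_0^2$.

In both cases the estimates follow by summation. ∎

Bender and Canfield [BC96] proved that if $1,u(1),u(2),\dots$ is a profile, then the sequence $h_0(u),h_1(u),\dots$ is log-concave. Convolution preserves log-concavity. Hence $h_d(P)$ is positive and log-concave in $d$ whenever $P$ is a sum of profiles. In particular, (1.3.1) defines profiles.

**(3.3) Lemma.** *Let $P=b_1+\dots+b_n$ be a sum of $n\ge3$ profiles and let $r\ge1$ be an integer. Let $x>0$ solve $\sum_{l\ge1} x^lP_l=r$, and put*
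$$a(l)=\frac{h_{r-l}(P)}{h_r(P)},\qquad v_k=\sum_l lx^lb_k(l),\qquad \sigma^2=\sum_kv_k\ge1,\qquad L=\lceil\gamma\sigma\rceil .$$
*Let $V$ be $1$ plus the sum of all the $v_k$ except the two largest. Then:*

1. *The probability distribution $\psi(d)=h_d(P)x^d\exp\{-\sum_lP_lx^l/l\}$ satisfies $\psi(d)\lesssim1/\sigma$ for all $d$, and $\psi(d)\asymp1/\sigma$ for $|d-r|\le L$.*
2. *We have $a(l)\lesssim x^l$ for all $l$, and $|\ln(a(l)/x^l)|\lesssim l/\sigma$ for $l\le L$.*
3. *We have $1-\tilde a(l)\lesssim l(l-1)/V$ for all $l$.*

*Proof.* The generating function of a profile tends to infinity at its radius of convergence, so $x$ exists.

The law $\psi$ is log-concave, with mean $r$ and variance $\sigma^2$. The largest atom of a log-concave law on $\mathbb Z$ with variance $v$ is $\asymp(1+v)^{-1/2}$ [BMM22]. Since $\sigma\ge1$, the fourth central moment of $\psi$ is $O(\sigma^4)$. It follows that on each side of $r$, the points at distance between $\gamma\sigma$ and $O(\sigma)$ carry mass $\gtrsim1$. One of them has mass $\gtrsim1/\sigma$, and unimodality gives Part (1).

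Part (2) follows from $a(l)=x^l\psi(r-l)/\psi(r)$ and the concavity of $\ln\psi$ on $[r-L,r+L]$.

For Part (3), sort the $v_k$ in decreasing order and deal them cyclically into three groups. This gives $\psi=\psi_1*\psi_2*\psi_3$ with log-concave factors, where $\max\psi_1\lesssim1/\sigma$ and $\max\psi_2,\max\psi_3\lesssim V^{-1/2}$. The first difference of a unimodal law has $\ell^1$ norm equal to twice its maximum. Hence the second difference of $\psi$ is $O(1/(\sigma V))$, and
$$\frac{\psi(r-l)}{\psi(r)}=1+l\beta+O\Big(\frac{l(l-1)}V\Big),\qquad\text{where }\ln(1+\beta)=O(1/\sigma).$$
For $l\le\sqrt V$ we divide by $(1+\beta)^l$. For larger $l$ the claim is trivial. ∎

### (3.4) Proof of Theorem 3.1

Every output of (1.3.1) satisfies $\sum_{l\ge1}a_j(l)P_l=r_j$. It also satisfies the stated inequalities. Indeed, $x$ and $h_{r-l}/h_r$ increase with $r$, and Part (2) of Lemma 3.3 compares light rows with heavy ones.

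Consider the families $b$ in which the heavy profiles are geometric, each light $b_k$ has support $[0,c_k]$, and $b_k\le b_1/\gamma$ for all $k$. We identify families that differ by a common factor $\lambda^l$. For two families $b$ and $b'$, let
$$\phi_k(l)=\frac1l\ln\frac{b'_k(l)}{b_k(l)},\qquad \operatorname{dist}(b,b')=\max\phi-\min\phi .$$
This is a complete metric.

Along the path $b_k(l)e^{tl\phi_k(l)}$, $0\le t\le1$, differentiation of (1.3.1) gives
$$-\frac1l\,\frac{d}{dt}\ln a_j(l)=\sum_{k,l'}\phi_k(l')\,b_k(l')D(l'),\tag{3.4.1}$$
where $b_k$ and $D$ are taken at the current point of the path. For a light row with sum $r$,
$$D(l')=\frac1l\Big(\frac{h_{r-l'}}{h_r}-\frac{h_{r-l-l'}}{h_{r-l}}\Big)\ge0 .$$
For a heavy row, $D(l')$ is a positive multiple of $l'x_j^{l'}$.

In both cases the weights $b_k(l')D(l')$ sum to $1$. The weights with $k=1$ have sum $\gtrsim1/n$, and $\phi_1$ is constant. Hence (1.3.1) contracts distances by the factor $1-\gamma/n$. Likewise, its transpose contracts them by $1-\gamma/m$.

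The composition of the two maps therefore sends some family $b_k(l)$ to $\lambda^lb_k(l)$. Summing the row equations and the column equations gives $\sum_lP_lQ_l=N=\sum_l\lambda^lP_lQ_l$, so $\lambda=1$.

We compute the fixed point by iteration, starting from profiles equal to $1$ on their supports. The first step has polynomial length. Hence all numbers that occur have logarithms of polynomial size, and polynomially many steps suffice. ∎

## 4. The lower bound

Our goal here is the following estimate.

**(4.1) Theorem.** *We have $\#(R,C)\ge\mathcal M\,N^{-O(K)}$.*

### (4.2) Flows

Consider a finite directed graph with integer lower and upper bounds and a weight $z_e>0$ on each arc. Let $f(\beta)$ be the sum of $\prod_ez_e^{t_e}$ over all integer flows $t$ that obey the bounds and have net outflow $\beta_u$ at each vertex $u$.

Leake and Mohammadi Yekta [LY26, Section 3.1] proved that
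$$f(\beta)^2\ge f(\beta+\delta)f(\beta-\delta)\quad\text{for all integer vectors }\beta,\delta.\tag{4.2.1}$$
Their theorem holds for every unimodular matrix, and we use it for incidence matrices. Infinite bounds are allowed by passing to the limit. We write $\mathbf e_u$ for the coordinate vector of a vertex $u$.

**(4.3) Lemma.** *For distinct vertices $u,v,w$ we have*
$$f(\beta+2\mathbf e_u)\,f(\beta+\mathbf e_v+\mathbf e_w)\le f(\beta+\mathbf e_u+\mathbf e_v)\,f(\beta+\mathbf e_u+\mathbf e_w).$$

*Proof.* We may assume that the coordinates of $\beta$ sum to $-2$. For $s,t\in\{0,1\}$, let
$$T_{st}=f\big(\beta+(1+s-t)\mathbf e_u+(1-s)\mathbf e_v+t\mathbf e_w\big).$$
We must show that $T_{10}T_{01}\le T_{00}T_{11}$.

Arrange $2\nu$ copies of the network in a cycle. Draw an arc from $v$ in copy $i+1$ to $w$ in copy $i$, with weight $z$ and flow $t_i\in\{0,1\}$. Prescribe the outflow $\beta+(1+\delta_i)\mathbf e_u+\mathbf e_v$ in copy $i$. This forces $t_{i-1}-t_i=\delta_i$.

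For $\delta_i=0$, the total weight is $T_{00}^{2\nu}+(zT_{11})^{2\nu}$. For $\delta_i=\pm(-1)^i$, it is $(zT_{10}T_{01})^\nu$. We apply (4.2.1) and let $\nu\to\infty$ to obtain
$$zT_{10}T_{01}\le\max\{T_{00},zT_{11}\}^2 .$$
It remains to optimize over $z>0$. ∎

For $0<\alpha<N$ and a positive function $F$ on $\{0,\dots,N\}$, let
$$\operatorname{cap}F=\min_{z>0}\sum_cF(c)z^{c-\alpha}.$$
Note that $\operatorname{cap}1\le e^{g(\alpha)}$.

**(4.4) Lemma.** *Let $T$ be a positive function on $\{0,\dots,N\}^2$ such that*

1. *$T(c,d+1)/T(c,d)$ is non-decreasing in $c$;*
2. *$T(d,d+1)/T(d,d)$ is non-increasing in $d$;*
3. *$\sum_dT(c,d)y^d$ is log-concave in $c$ for every $y>0$.*

*Then*
$$\min_{z>0}\sum_cT(c,c)z^{c-\alpha}\ \ge\ e^{-g(\alpha)}\inf_{x,y>0}\sum_{c,d}T(c,d)x^{c-\alpha}y^{d-\alpha}.$$

*Proof.* We first show that positive log-concave functions $F$ and $G$ satisfy
$$\operatorname{cap}F\cdot\operatorname{cap}G\le\operatorname{cap}1\cdot\operatorname{cap}(FG).\tag{4.4.1}$$
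The derivative $\partial_s\partial_t\ln\operatorname{cap}(F^sG^t)$ equals $\mathbf E(\phi\ln G)$. Here the expectation is taken under the optimally tilted law, and $\phi$ is $\ln F$ minus its orthogonal projection onto the affine functions.

Extend all functions piecewise linearly. Since $\phi$ is concave, it is non-negative on an interval and negative outside it. Subtracting from $\ln G$ its chord over this interval does not change the expectation, and it makes the integrand non-negative. So the mixed derivative is non-negative, which proves (4.4.1).

Now define $G$ by $G(d+1)/G(d)=T(d,d+1)/T(d,d)$. It is log-concave by (2). Multiplying the ratios in (1), we get $G(c)T(c,d)\le T(c,c)G(d)$ for all $c$ and $d$.

Let $y$ attain $\operatorname{cap}G$, and put $F(c)=\sum_dT(c,d)y^{d-\alpha}$. Then $F(c)G(c)\le T(c,c)\operatorname{cap}G$. By (3) we may apply (4.4.1), and the lemma follows. ∎

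For profiles $\phi$ and $\phi_1,\dots,\phi_n$, define
$$\Gamma_{jk}(\phi)=\inf_t\Big\{\sum_{l\ge1}\frac{\phi(l)e^{tl}}l-t\zeta_{jk}\Big\},$$
$$S_j(\phi_1,\dots,\phi_n)=\inf_{t_1,\dots,t_n}\Big\{\ln h_{r_j}(p)-\sum_kt_k\zeta_{jk}\Big\},\quad\text{where }p_l=\sum_k\phi_k(l)e^{t_kl}.$$
Define $S^k$ for the columns in the same way. We write $1$ for the constant profile and for a family of constant profiles. Thus $\Gamma_{jk}(1)=g(\zeta_{jk})$.

**(4.5) Proposition.** *We have*
$$\ln\#(R,C)\ge\sum_jS_j(1)+\sum_kS^k(1)-\sum_{j,k}\Gamma_{jk}(1).$$

*Proof.* We regard a table as a flow from the rows to the columns, with values in $\{0,\dots,N\}$. Add a root, joined to every vertex by two opposite unbounded arcs of small weight $\eta$.

To *cut* the cell $(j,k)$ means to replace its arc by an arc from row $j$ to the root and an arc from the root to column $k$, with the same bounds. Every arc that comes from the cell $(j,k)$ has its own parameter $z>0$, and it contributes $z^{t-\zeta_{jk}}$ when it carries $t$ units. For a given set of cut cells, consider the infimum of the total weight over all the parameters.

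We claim that cutting one more cell multiplies this infimum by at most $e^{g(\zeta_{jk})}$. Fix the other parameters. Let $T(c,d)>0$ be the weight of the rest of the network when the two new arcs carry $c$ and $d$ units. The three conditions of Lemma 4.4 hold:

- condition (1) is Lemma 4.3 with $u$ the root;
- condition (2) is Lemma 4.3 with $u$ the column $k$;
- condition (3) follows from (4.2.1).

The claim follows from Lemma 4.4.

When all cells are cut, the infimum is at least $\exp\{\sum_jS_j(1)+\sum_kS^k(1)\}$. When no cell is cut, it is at most the value at $z=1$, which tends to $\#(R,C)$ as $\eta\to0$. ∎

### (4.6) Proof of Theorem 4.1

For a light row, put $M_j=\ln h_{r_j}(P)$. This equals $S_j(b)$, because $t=0$ is a stationary point of the convex function defining $S_j(b)$. For a heavy row, put
$$M_j=\sum_k\Gamma_{jk}(b_k)=\langle a_j,P\rangle-r_j\ln x_j .$$
Define $M^k$ likewise. Since $\Gamma_{jk}(a_jb_k)=\langle a_j,b_k\rangle$, we have
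$$\ln\mathcal M=\sum_jM_j+\sum_kM^k-\sum_{j,k}\Gamma_{jk}(a_jb_k).$$
By Proposition 4.5 and symmetry, it suffices to prove the two inequalities
$$\Gamma_{jk}(1)+\Gamma_{jk}(a_jb_k)\ge\Gamma_{jk}(a_j)+\Gamma_{jk}(b_k),\tag{4.6.1}$$
$$S_j(1)-M_j\ge\sum_k\big(\Gamma_{jk}(1)-\Gamma_{jk}(b_k)\big)-\begin{cases}g(r_j),&j\le K,\\ O(1/j),&j>K.\end{cases}\tag{4.6.2}$$
Whenever we take the logarithm of a finitely supported profile, we first continue it geometrically with a tiny ratio, which afterwards tends to $0$.

*Proof of (4.6.1).* The derivative $\partial_s\partial_t\Gamma_{jk}(a_j^sb_k^t)$ is a positive multiple of the covariance of $l^{-1}\ln a_j(l)$ and $l^{-1}\ln b_k(l)$ under a certain law on $l$. Both functions are non-increasing, so their covariance is non-negative.

*Proof of (4.6.2) for a heavy row.* Let $z_1,\dots,z_n>0$, and let $h_d$ be the coefficients of $\prod_k(1-xz_k)^{-1}$. By log-concavity, $h_d\le h_{r_j}\lambda^{d-r_j}$ for some $\lambda>0$ and all $d$. Hence, for a suitable $x$,
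$$e^{g(r_j)}h_{r_j}\ge x^{-r_j}\prod_k\frac1{1-xz_k}\ge\prod_ke^{g(\zeta_{jk})}z_k^{\zeta_{jk}},$$
as required.

*Proof of (4.6.2) for a light row.* Write $\zeta_k=\zeta_{jk}$ and $w_k=\zeta_k(1+\zeta_k)$.

Apply Lemma 3.3 to a light column $k$. The variance belonging to a row $i\le j$ is $\gtrsim\sum_lla_j(l)b_k(l)$. This sum is $\asymp w_k$ by Lemma 3.2, because $a_j(l)b_k(l)\lesssim(x_1y_1)^l\le1$. Therefore
$$1-\tilde b_k(l)\lesssim\frac{l(l-1)}{jw_k}.\tag{4.6.3}$$

Consider the function
$$\Phi(s)=S_j(\tilde b_1^{\,s},\dots,\tilde b_n^{\,s})-\sum_k\Gamma_{jk}(\tilde b_k^{\,s}),\qquad0\le s\le1 .$$
Passing from $b$ to $\tilde b$ changes the two terms by the same amount. So we must show that $\Phi(1)-\Phi(0)\lesssim1/j$.

At the minimizers we obtain profiles
$$u_k(l)=\tilde b_k(l)^sq_k^l\qquad\text{and}\qquad u'_k(l)=\tilde b_k(l)^se^{t_kl}a'(l),$$
both with sum $\zeta_k$ over $l\ge1$. Here $a'$, and below $x'$, $v'_k$, $\sigma'$ and $V'$, are the quantities of Lemma 3.3 for the profiles $\tilde b_k(l)^se^{t_kl}$ and the sum $r_j$. Since $\tilde b_k=1$ for heavy columns,
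$$\Phi'(s)=\sum_{k>K}\sum_{l\ge1}\frac{u_k(l)-u'_k(l)}l\,\ln\frac1{\tilde b_k(l)} .$$
We can write $u'_k(l)=u_k(l)\lambda_k^l\tilde a'(l)$. The two sums are equal, so $\lambda_k\ge1$. By Part (3) of Lemma 3.3,
$$u_k(l)-u'_k(l)\lesssim u_k(l)\,\frac{l(l-1)}{V'}.\tag{4.6.4}$$

Next we show that $q_k/(1-q_k)\le4\zeta_k$ for light $k$. If $\zeta_k\le1/2$, this follows from $q_k\le\zeta_k$. Otherwise, (4.6.3) and $j>K$ give $\tilde b_k(l)\ge1/2$ for $l\le\lceil8\zeta_k\rceil$. The sum of $q_k^l$ over these $l\ge1$ is then at most $2\zeta_k$, and the claim follows.

We also claim that $v'_k\gtrsim w_k$ for all $k$. The profile $\hat u_k(l)=\tilde b_k(l)^s(x'e^{t_k})^l$ satisfies $\hat u_k\gtrsim u'_k$, so its sum is $\gtrsim\zeta_k$. This settles the case $\zeta_k\le1$. It also settles the case of a heavy column, where $\hat u_k$ is geometric.

In the remaining case, the heavy columns give $\sigma'\gtrsim\sqrt K\zeta_k$. By Lemma 3.3 and (4.6.3), we have $u'_k(l)\gtrsim(x'e^{t_k})^l$ for $l\le\gamma\sqrt K\zeta_k$. Since the sum of $u'_k$ is $\zeta_k$, this forces $x'e^{t_k}<1$. Thus Lemma 3.2 applies to $\hat u_k$, and the claim follows.

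Every heavy $w_k$ is $\gtrsim$ every light one, so $V'\gtrsim W:=\sum_{k>K}w_k$.

Finally, $\int_0^1b^s\ln(1/b)\,ds=1-b$. From (4.6.3), (4.6.4) and Lemma 3.2 we conclude that
$$\Phi(1)-\Phi(0)\lesssim\frac1W\sum_{k>K}\frac1{jw_k}\sum_ll(l-1)^2\Big(\frac{4\zeta_k}{1+4\zeta_k}\Big)^l\lesssim\frac1W\sum_{k>K}\frac{w_k}j=\frac1j .\qquad∎$$

## 5. A single row

Fix a light row with sum $r$ and profile $a$, and fix $\hat y_k=y_ke^{i\varphi_k}$ for $k\le K$. Put
$$H(p)=\frac{h_r(p+Y)}{h_r(P)},\qquad\rho_l=\frac{P^\circ_la(l)}l,\qquad|w|^2=\sum_l\rho_l|w_l|^2,\qquad E_\omega=\frac{e_{a\omega}}{\|e_{a\omega}\|_a}.$$
Vectors are indexed by the $l$ with $\rho_l>0$. The two estimates announced in Section 2.3 are as follows.

**(5.1) Theorem.**

1. *There is a complex measure $\mu$ such that $H=\int E_\omega\,d\mu(\omega)$ and*
$$\int e^{-|\omega-w|^2/4}\,d|\mu|(\omega)\lesssim1\quad\text{for all complex }w.$$
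*The total variation of $\mu$, and $|\omega|$ on its support, are at most $N^{O(1)}$. In time polynomial in $N$ and $1/\eta$, one can compute a finitely supported measure with the same bounds that represents $H$ up to an error $\eta$ in $\|\cdot\|_a$.*
2. *For all complex $w$,*
$$|H(P^\circ w)|\le\exp\Big\{\frac12\sum_l\rho_l\big(|w_l|^2-1\big)\Big\}.$$

### (5.2) Preliminaries

By (2.2.1), the function
$$\kappa(\omega,w)=E_\omega(P^\circ w)\exp\Big\{-\frac12\sum_l\rho_l\big(|w_l|^2-1\big)\Big\}\quad\text{satisfies}\quad|\kappa(\omega,w)|=e^{-|\omega-\bar w|^2/2}.\tag{5.2.1}$$

Let $x,\psi,v_k,\sigma,L,V$ be as in Lemma 3.3. For $k\le K$ put $q_k=xy_k<1$, and let
$$q=q_K,\quad v_*=v_K=\frac q{(1-q)^2},\quad\hat\rho_l=\frac{P^\circ_lx^l}l,\quad v^\circ=\sum_l\hat\rho_ll^2,\quad\sigma_2^2=1+\sum_{k\ge2}v_k .$$
For light $k$ we have $x^lb_k(l)\lesssim q^l$. So Lemma 3.2 applies to these profiles, and $v_k\lesssim v_*$. In particular,
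$$1+Kv_*+v^\circ\lesssim V\le\sigma_2^2\le2\sigma^2\lesssim N^2 .$$
We will use the normalization
$$h_r(P)\asymp\frac{x^{-r}}\sigma\,e^{\sum_l\hat\rho_l}\prod_{k\le K}\frac1{1-q_k}.\tag{5.2.2}$$

For $\xi=xe^{\tau+i\theta}$, define $\omega(\xi)$ by $\omega_l=\xi^l/a(l)$ for $l\le L$, and $\omega_l=0$ for $l>L$. Let
$$\Xi(\tau)=\ln\|e_{a\omega(\xi)}\|_a-\sum_l\hat\rho_l=\frac12\sum_{l\le L}\frac{\hat\rho_l^2}{\rho_l}e^{2\tau l}+\frac12\sum_l\rho_l-\sum_l\hat\rho_l .$$
For $l\le L$ we write $\rho_l=\hat\rho_le^{-D_l}$ with $|D_l|\lesssim l/\sigma$, and we use the identity
$$e^{D+2\tau l}+e^{-D}-2=(e^{2\tau l}-1)+(e^D-1)(e^{2\tau l}-1)+(e^D+e^{-D}-2).$$
For $l>L$ we use $\rho_l\lesssim\hat\rho_l$ and $\sum_{l>L}\hat\rho_l\le v^\circ/L^2\lesssim1$. This gives
$$\Xi(\tau)\le\frac12\sum_l\hat\rho_l(e^{2\tau l}-1)+O\Big(1+\frac1\sigma\sum_l\hat\rho_l\,l\,|e^{2\tau l}-1|\Big).\tag{5.2.3}$$

We split $H=H_0+H_1$, where $H_0$ is obtained from $H$ by setting $p_l=0$ for $l>L$.

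### (5.3) The main part $H_0$

We apply Cauchy's formula on the circle $|\xi|=xe^\tau$ to
$$\xi^{-r}e_{a\omega(\xi)}(p)\prod_{k\le K}(1-\xi\hat y_k)^{-1}.$$
By (5.2.2), the resulting measure has density in $\theta$ of absolute value
$$\asymp\sigma e^{\Xi(\tau)-r\tau}\prod_{k\le K}\frac{1-q_k}{|1-q_ke^{\tau+i(\theta+\varphi_k)}|}.$$

Suppose that $0\le\tau\le\gamma/\sigma_2$. Then $q_ke^\tau<1$ for $k\ge2$. By (5.2.3) and Lemma 3.2,
$$e^{\Xi(\tau)-r\tau}\prod_{k=2}^K\frac{1-q_k}{1-q_ke^\tau}\lesssim1 .$$
Indeed, the terms of the logarithm that are linear in $\tau$ have a non-positive sum, and the remaining terms are $O(1+\tau^2\sigma_2^2)$.

Let $\lambda=\ln(1/q_1)$. We choose $\tau$ as follows.

- If $\lambda\ge\gamma/(2\sigma_2)$, then $\sigma\lesssim\sigma_2$, and we take $\tau=0$.
- Otherwise $\sigma\lambda\lesssim1$, and we take $\tau=\gamma/\sigma_2$. The contour then crosses the single pole $\xi=1/\hat y_1$. Its residue is an atom of mass $\lesssim\sigma\lambda\lesssim1$. On the circle, the factor with $k=1$ is $\lesssim\lambda/(\tau+|\theta+\varphi_1|)$.

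In both cases, with angles reduced to $[-\pi,\pi]$, the density is
$$\lesssim\sigma_2\Big(1+\frac{v_2(\theta+\varphi_1)^2}3\Big)^{-1/2}\ \prod_{k=2}^K\Big(1+\frac{v_k(\theta+\varphi_k)^2}3\Big)^{-1/2}.\tag{5.3.1}$$

Write $\omega_\theta=\omega(xe^{\tau+i\theta})$. Given $w$, let $\theta_0$ minimize $|\omega_\theta-w|$. By the triangle inequality and Lemma 3.2,
$$4|\omega_\theta-w|^2\ge|\omega_\theta-\omega_{\theta_0}|^2\ge\gamma v^\circ\min\big\{(\theta-\theta_0)^2,\,1/v_*\big\}-O(1).$$

The integral of a product of translates of even functions, each decreasing in $|\theta|$, is largest when all the translations vanish. So we may take $\varphi_k=0$ and $\theta_0=0$.

Let $v'=v_2+\dots+v_K\ge v_*$. Dealing $v_2,v_2,v_3,\dots,v_K$ alternately into two groups shows that (5.3.1) is $\lesssim\sigma_2/(1+v'\theta^2)$. Hence the density, multiplied by $e^{-|\omega_\theta-w|^2/4}$, is
$$\lesssim\frac{\sigma_2\exp\{-\gamma v^\circ\min(\theta^2,1/v_*)\}}{1+v'\theta^2}\lesssim\frac{\sigma_2}{1+\sigma_2^2\theta^2}.\tag{5.3.2}$$
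The integral of the last function is $O(1)$.

If all $\varphi_k=0$ and $w\ge0$, then $\theta_0=0$, so in that case (5.3.2) holds pointwise.

### (5.4) The remainder $H_1$

For large $l$, the value $a(l)$ can be far smaller than $x^l$, so we need other contours. We will represent $H_1$ by a measure whose total variation tends to $0$ as $K\to\infty$, uniformly in all the data. Let
$$\Psi_1(\xi)=\frac{\exp\{\sum_{l>L}p_l\xi^l/l\}-1}{\prod_{k=1,2}(1-y_Ke^{i\varphi_k}\xi)},\qquad\Psi_2(\xi)=\exp\Big\{\sum_{l\le L}\frac{p_l\xi^l}l\Big\}\frac{\prod_{k=1,2}(1-y_Ke^{i\varphi_k}\xi)}{\prod_{k\le K}(1-\hat y_k\xi)}.$$
Then $h_r(P)H_1$ is the sum, over $L<s\le r$, of the coefficient of $\xi^s$ in $\Psi_1$ times the coefficient of $\xi^{r-s}$ in $\Psi_2$. In the first coefficient we may set $p_l=0$ for $l>s$.

Fix $s$. Choose $0<\Delta\le\ln r$ so that $\sum_lP_lx^le^{-\Delta l}=r-s+1$, and put
$$J=\sum_l\frac{P_lx^l(1-e^{-\Delta l})}l,\qquad I=J-\Delta(r-s)\ge0 .$$
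Apply Part (1) of Lemma 3.3 with $r-s+1$ in place of $r$. The variance there is at most $\sigma^2$, so $\psi(r-s)\gtrsim e^{-I}/\sigma$. Hence $a(s)\gtrsim x^se^{-I}$. By log-concavity,
$$a(l)\gtrsim x^le^{-Il/s}\quad\text{for }l\le s .$$

We extract the first coefficient on the circle $|\xi_1|=xe^{-I/(2s)}q^{-1/4}$. We extract the second on the circle $|\xi_2|=xe^{-\Delta/2}$. The integrand is a multiple of a difference of two coherent states, and we bound its pieces in turn.

*The variables $p_l$ with $l>L$.* By Lemma 3.2, they add to the logarithm of the norm at most
$$\sum_{L<l\le s}\frac{P^\circ_l|\xi_1|^{2l}}{l\,a(l)}\lesssim\sum_{l>L}\hat\rho_lq^{-l/2}\lesssim\frac1{L^2}\sum_{k>K}\sum_{l\ge2}l\sqrt{x^lb_k(l)}\lesssim1 .$$

*The denominator of $\Psi_1$.* Since $y_K|\xi_1|\le q^{3/4}$, the integral of its reciprocal in absolute value is $\lesssim1/(1-q)$.

*The powers of $\xi_1$ and $\xi_2$.* We have $|\xi_1|^{-s}|\xi_2|^{s-r}=x^{-r}q^{s/4}e^{J/2}$. By (5.2.3),
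$$e^{J/2+\Xi(-\Delta/2)}\lesssim e^{O(s/\sigma)}\prod_{k\le K}\Big(\frac{1-q_ke^{-\Delta}}{1-q_k}\Big)^{1/2}.$$

*The heavy columns.* After we divide by (5.2.2), column $k\le K$ contributes $f_k(\theta+\varphi_k)$, where
$$f_k(\theta)=\frac{\sqrt{(1-q_k)(1-q_ke^{-\Delta})}}{|1-q_ke^{-\Delta/2+i\theta}|}\le1 .$$
Let $d(\theta)=|1-e^{-\Delta/2+i\theta}|$, so that $d(\theta)\ge d(0)$ and $d(\theta)\gtrsim|\theta|$. Let $\alpha_k=q_k/(1-q_k)$ and $\alpha=\alpha_K\le\alpha_k$. Then
$$f_k(\theta)\asymp\frac{(1+\alpha_kd(0))^{1/2}}{1+\alpha_kd(\theta)} .$$
Consequently,
$$f_k(\theta)\lesssim\big(1+\alpha d(\theta)\big)^{-1/2},\qquad f_k(\theta)\,\big|1-qe^{-\Delta/2+i\theta}\big|\lesssim(1-q)\big(1+\alpha d(0)\big)^{1/2}.$$
We use the second bound for $k=1,2$, the first for $k=3,\dots,8$, and $f_k\le1$ for the other columns. Columns $3$ and $4$ cancel the factor $1+\alpha d(0)$. The product of the bounds for columns $5$ to $8$ has integral $\lesssim1-q$. So the heavy columns contribute $O((1-q)^3)$ in all.

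Thus the term with index $s$ has total variation $\lesssim\sigma(1-q)^2q^{s/4}e^{O(s/\sigma)}$.

Let $\Lambda=\sigma\ln(1/q)$. Since $\sigma^2\ge\max\{1,Kv_*\}$, we have $\Lambda\ge\min\{K^{1/4},\frac12\ln K\}$. In particular, $e^{O(s/\sigma)}\le q^{-s/8}$. Summing over $s>L$, we bound the total variation by
$$O\big(\sigma(1-q)q^{L/8}\big)=O\big(\Lambda e^{-\gamma\Lambda}\big),$$
which tends to $0$ as $K\to\infty$.

### (5.5) Proof of Theorem 5.1

*Part (1).* Let $\mu$ be the sum of the measures of Sections 5.3 and 5.4. It consists of $O(N)$ integrals over at most two angles, and at most one atom. On its support $|\omega|^2\lesssim N$. The densities and the vectors $\omega$ and $E_\omega$ are Lipschitz in the angles, with constants $N^{O(1)}$. Riemann sums therefore give the finitely supported measure.

*Part (2).* The coefficients of $h_r$ are non-negative, so we may assume that all $\varphi_k=0$ and that $w=1+z\ge0$. Let
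$$G(z)=H\big(P^\circ(1+z)\big)e^{-\sum_l\rho_lz_l}.$$
Then $G(0)=1$. Also $\nabla G(0)=0$, because $\partial h_r/\partial p_l=h_{r-l}/l$. We must show that $G(z)\le e^{|z|^2/2}$ for real $z\ge-1$.

*Step 1: the main part is nearly one-dimensional.* Let $\ell$ be the vector with $\ell_l=l$. Take a point $\xi=xe^{\tau+i\theta}$ of the main part, the atom included. Put $t=1+\sigma_2|\theta|$ and $\beta=\xi/a(1)$.

Then $|\beta-1|\lesssim t/\sigma_2$, and $\omega_l=\beta^l/\tilde a(l)$ for $l\le L$. By Lemma 3.3,
$$\omega_l-1=(\beta-1)l+O\big(t^2\,l(l-1)e^{\tau l}/V\big).$$
This also holds for $l>L$, since then $l\ge2$ and $l\gtrsim\sigma_2$. By Lemma 3.2,
$$|\omega-1-(\beta-1)\ell|\lesssim\frac{t^2\sqrt{v^\circ v_*}}V\lesssim\frac{t^2}{\sqrt K},\qquad|(\beta-1)\ell|\lesssim\frac{t\sqrt{v^\circ}}{\sigma_2}.\tag{5.5.1}$$

*Step 2: large $z$.* By (5.2.1),
$$G(z)e^{-|z|^2/2}\le\int e^{-|\omega-w|^2/2}\,d|\mu| .$$
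The remainder $H_1$ contributes at most $1/3$. By (5.3.2), the points with $t>t_0$ contribute at most $1/3$, if $t_0$ is a large absolute constant.

The remaining points have $|\omega-1|\lesssim t_0^2$ by (5.5.1). So they contribute at most $1/3$ once $|z|\ge T$, where $T\ge1$ is an absolute constant. This proves the claim for $|z|\ge T$.

*Step 3: reduction to one variable.* If $v^\circ\ge\sqrt Kv_*$, let $\Pi$ be the orthogonal projection onto the line spanned by $\ell$. Otherwise let $\Pi=0$. In both cases, (5.5.1) shows that $\omega-1$ lies within $O(t^2K^{-1/4})$ of the range of $\Pi$.

We have
$$G(z)=\int\kappa(\omega,1)\exp\Big\{\sum_l\rho_l(\omega_l-1)z_l\Big\}\,d\mu .$$
For complex $z$ with $|z|\le2T$, the integrand is $O(e^{-|\omega-1|^2/4})$. By (5.3.2) and Section 5.4, the supremum of $|G(z)-G(\Pi z)|$ over this ball tends to $0$ as $K\to\infty$.

The difference $G(z)-G(\Pi z)$ vanishes to second order at $0$. So for large $K$ the Schwarz lemma gives
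$$|G(z)-G(\Pi z)|\le|z|^2/10\quad\text{for }|z|\le2T.\tag{5.5.2}$$

*Step 4: bounded $z$.* Let $z\ge-1$ be real with $|z|\le T$. It suffices to find $z'$ such that
$$\Pi z'=\Pi z,\qquad|z'|\le2|z|,\qquad G(z')\le1 .$$
Indeed, (5.5.2) then gives $G(z)\le1+|z|^2/2$. Write $\Pi z=c\ell$.

If $c\ge0$, take $z'=c\ell$. Since $a(l_1+\dots+l_i)\le a(l_1)\cdots a(l_i)$, Taylor's formula gives
$$H\big(P^\circ(1+z')\big)=\sum_{i\ge0}\frac1{i!}\sum_{l_1,\dots,l_i}a(l_1+\dots+l_i)\prod_{s=1}^i\frac{P^\circ_{l_s}z'_{l_s}}{l_s}\le e^{\sum_l\rho_lz'_l}.$$

If $c<0$, then $v^\circ\ge\sqrt Kv_*$. Take $z'_l=(1-u)^l-1$, with $0<u\le1$ chosen so that $\Pi z'=c\ell$. Such a $u$ exists because $z\ge-1$.

To bound $u$, note first that $|\ell|^2\asymp v^\circ$, since $\sum_{l>L}\hat\rho_ll^2\lesssim v^\circ v_*/L^2\lesssim v^\circ/K$. Next,
$$lu-\binom l2u^2\le1-(1-u)^l\le lu .$$
By Lemma 3.2, the coefficient of $\ell$ in the projection of the vector $1-(1-u)^l$ is at least $u(1-O(u\sqrt{v_*}))$. This coefficient increases with $u$, and $|c|\sqrt{v_*}\lesssim TK^{-1/4}$. Hence $u\le2|c|$, and $|z'|\le u|\ell|\le2|z|$.

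Finally, multiply all the light profiles $b_k(l)$ by $e^{-sl}$. By (3.4.1), the ratios $h_{r-l}/h_r$ do not decrease as $s\ge0$ grows. Therefore
$$\frac d{ds}\ln h_r\le-\sum_lP^\circ_le^{-sl}a(l).$$
Integrating up to $e^{-s}=1-u$ gives $G(z')\le1$. ∎

## 6. Products of rows

Let $H_j$ denote the function $H$ of Section 5 for the light row $j$. We now multiply these functions together.

**(6.1) Theorem.**

1. *For every interval $\mathcal J$ of light rows, the product $\prod_{j\in\mathcal J}H_j$ has norm at most $N^{O(1)}$ with respect to $U=\sum_{j\in\mathcal J}a_j$.*
2. *In time polynomial in $N$ and $1/\eta$, one can compute a finite linear combination $f$ of coherent states such that*
$$\Big\|f-\prod_{j>K}H_j\Big\|_{Q^\circ}\le\eta .$$

**(6.2) Lemma.** *Let $H$ and $a$ be as in Section 5. Suppose that $U\ge(i-1)a$ for some integer $i\ge4$. Then for every $u$, the function $He_u/\|e_u\|_U$ has an expression of cost $1+O(1/i)$ with respect to $\|\cdot\|_{U+a}$.*

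*Proof.* Write $u=U\bar w$, and put $u_0=(U+a)\bar w$. Let $\|f\|_2=(\mathbf E|f|^2)^{1/2}$ for the Gaussian measure that belongs to $U+a$. Completing the square shows that
$$(\mathcal Uf)(p)=\frac{e_{u_0}(p)}{\|e_{u_0}\|_{U+a}}\,f(p-P^\circ w)$$
is an isometry from $\|\cdot\|_2$ to $\|\cdot\|_{U+a}$. It sends coherent states to multiples of coherent states.

Comparing values at $p=P^\circ w$, we find that
$$\frac{He_u}{\|e_u\|_U}=\mathcal U\int\kappa(\omega,w)\,e_\delta\,d\mu(\omega),\qquad\text{where }\delta=a(\omega-\bar w).$$
So it suffices to bound the cost of this integral in $\|\cdot\|_2$. We have $\|e_\delta\|_2=e^{\|\delta\|^2/2}$, where
$$\|\delta\|^2=\sum_l\frac{P^\circ_l|\delta_l|^2}{l\,(U_l+a(l))}\le\frac{|\omega-\bar w|^2}i .$$

On the circle $|t|=1/\|\delta\|$, Cauchy's formula gives
$$\langle\delta,p\rangle=\frac1{2\pi\sqrt{-1}}\oint\frac{e_{t\delta}\,dt}{t^2},\qquad e_\delta-1-\langle\delta,p\rangle=\frac1{2\pi\sqrt{-1}}\oint\frac{e_{t\delta}\,dt}{t^2(t-1)},$$
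the second formula being used only when $\|\delta\|\le1/2$. Hence $\langle\delta,p\rangle$ has cost $O(\|\delta\|)$. For every $\delta$, the function $e_\delta-1-\langle\delta,p\rangle$ has cost $O(\|\delta\|^2e^{\|\delta\|^2/2})$. When $\|\delta\|>1/2$, this follows by bounding its three terms separately.

By (5.2.1) and Part (1) of Theorem 5.1, the integral equals $m_0+\langle m_1,p\rangle$ plus a function of cost $O(1/i)$, where
$$m_0=\int\kappa\,d\mu,\qquad m_1=\int\kappa\,\delta\,d\mu,\qquad\|m_1\|\lesssim i^{-1/2}.$$
Part (2) of Theorem 5.1 says exactly that $|m_0|\le1$.

If $|m_0|\ge1/2$, then $m_0+\langle m_1,p\rangle$ equals $m_0e_{m_1/m_0}$ plus a function of cost $O(1/i)$. Otherwise its cost is at most $1/2+O(i^{-1/2})\le1+O(1/i)$. ∎

The proof is constructive. We use the finitely supported measure of Theorem 5.1, which changes $m_0$ by at most $\eta$ in view of (2.2.3), and we replace the contour integrals by Riemann sums. For $\eta\le1/N$ this yields, in polynomial time, a finite expression with cost $1+O(1/i)$ and error $O(\eta)$.

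**(6.3) Lemma.** *Let $f$ be a convex combination of finitely many unit vectors in a Hilbert space. From their Gram matrix one can select $t$ of them, with repetitions allowed, whose average is within $2/\sqrt t$ of $f$.*

*Proof.* Suppose that $f_1,\dots,f_s$ have been chosen, and let $D=\sum_{i\le s}(f_i-f)$. The weighted average of $\operatorname{Re}(D,f'-f)$ over the given vectors $f'$ is $0$. We choose $f_{s+1}$ for which this quantity is non-positive. Then $\|D\|^2$ grows by at most $4$. ∎

### (6.4) Proof of Theorem 6.1

Multiply the rows of $\mathcal J$ in increasing order of the index. By (2.2.2) and Theorem 5.1, each of the first three multiplies the cost by at most $N^{O(1)}$. The light profiles decrease with $j$, so Lemma 6.2 applies to the $i$-th row for $i\ge4$. The total cost is at most
$$N^{O(1)}\prod_{i\le m}\big(1+O(1/i)\big)=N^{O(1)} .$$
This proves Part (1).

For Part (2), we carry out these steps with finite sums. After each row we shorten the sum by Lemma 6.3, which does not increase the cost. Since the cost stays below $N^{O(1)}$, keeping $N^{O(1)}/\eta_1^2$ terms makes the error of each step at most $\eta_1$.

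An error made at one step is later multiplied by the product of the remaining $H_j$. By (2.2.2) and Part (1), the final error is at most $N^{O(1)}\eta_1$. We choose $\eta_1$ accordingly.

It remains to bound the size of the numbers. Measure exponents in the norm $\|\cdot\|$ from the proof of Lemma 6.2. A new exponent is either $u+a\omega$ or lies within $O(1)$ of $u_0$. The squared norm of $u_0$ is at most $i/(i-1)$ times that of $u$. So all exponents have polynomial norm, and all numbers have polynomially many digits before the binary point.

We round the list of terms after each step and include the rounding in $\eta_1$. All comparisons need only be made approximately. Polynomial precision therefore suffices. ∎

## 7. Proof of Theorem 1.1

### (7.1) An algorithm polynomial in $N$ and $1/\epsilon$

If $\min\{m,n\}\le K$, dynamic programming computes $\#(R,C)$ exactly in time $N^{O(K)}$. Otherwise we compute the mean field and go through the $N^{O(K)}$ choices of roots of unity in Proposition 2.1.

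For each choice, Theorem 6.1 gives a sum $f=\sum_s\alpha_se_{u_s}$. We replace $[A,B]$ by
$$[f,B]\prod_{j>K}h_{r_j}(P)=\sum_s\alpha_sB(u_s)\prod_{j>K}h_{r_j}(P).$$
The values $B(u_s)$ are computed from the recurrence $dh_d=\sum_lp_lh_{d-l}$.

Part (1) of Theorem 6.1, applied to the columns, gives $\|B\|'\le N^{O(1)}\prod_{k>K}h_{c_k}(Q)$. By (2.2.4) and Theorem 4.1, the total error is at most
$$\eta N^{O(1)}\mathcal M\le\eta N^{O(K)}\,\#(R,C).$$
Since $K$ is an absolute constant, it suffices to take $\eta=\epsilon N^{-O(K)}$.

We now remove the polynomial dependence on $N$. From here on the margins need not be sorted. Let $m,n\ge2$ and $\nu=m+n$. Transposing if necessary, suppose that $S=r_m$ is the smallest of all the margins. Put
$$R^-=(r_1+S,\,r_2,\dots,r_{m-1},\,0),\qquad\varrho(R,C)=\frac{\#(R,C)}{\#(R^-,C)} .$$

**(7.2) Lemma.** *Let $T\ge S\nu^3/\gamma$. Suppose that $r_j$ and $c_k$ are lowered by the same integer, and that both remain at least $T$. Then $\ln\varrho$ changes by $O(S\nu^3/T)$.*

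*Proof.* We write $\beta$ for a pair of margins and $\beta^-$ for the pair with $R^-$ in place of $R$. Let $\mathbf d$ raise $r_j$ and $c_k$ by $1$, and put
$$\phi(\beta)=\ln\frac{\#(\beta+\mathbf d)}{\#(\beta)}\ge0 .$$
Then $1-e^{-\phi(\beta)}$ is the fraction of tables with margins $\beta+\mathbf d$ whose $(j,k)$ entry is zero.

Suppose that $r_j,c_k\ge T/2$. A table with a zero at $(j,k)$ has entries at least $T/(2\nu)$ at some positions $(j,k')$ and $(j',k)$. For each $1\le s\le T/(2\nu)$, we can move $s$ units from these two positions to $(j,k)$ and $(j',k')$. Any table arises in this way at most $mn$ times. Hence $\phi(\beta)\lesssim\nu^3/T$.

Let $\beta'$ be obtained from $\beta$ by moving one unit from some other row sum to $r_j$. We apply Lemma 4.3 twice, with $u$ the column $k$ and with $u$ the row $j$. This gives
$$\phi(\beta+\mathbf d)\le\phi(\beta')\le\phi(\beta).$$
Now move $S$ units from row $m$ to row $j$, and then from row $j$ to row $1$. We obtain
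$$\phi(\beta+S\mathbf d)\le\phi(\beta^-)\le\phi(\beta-S\mathbf d).$$
The change of $\ln\varrho$ is the sum of $\phi(\beta)-\phi(\beta^-)$ along a progression with step $\mathbf d$. Both bounds telescope, so the change is at most $S\max\phi$ in absolute value. ∎

Let $\operatorname{vol}(R,C)$ be the volume of the transportation polytope, in the coordinates given by the first $m-1$ rows and the first $n-1$ columns. The next estimate is essentially that of [DKM97].

**(7.3) Lemma.** *Let $0<\delta<\gamma$, and suppose that all margins are at least $\nu^5/\delta$. Then $\#(R,C)=(1+O(\delta))\operatorname{vol}(R,C)$. Changing each margin by at most $1$, with the two totals kept equal, changes the volume by a factor $1+O(\delta)$.*

*Proof.* The polytope contains a point all of whose entries are at least $\nu^4/\delta$. Consider the two homothetic copies of the polytope about this point, with ratios $1\pm O(\delta/\nu^2)$. The union of the unit cubes centered at the lattice points of the polytope lies between these copies. So does the polytope of the changed margins. The dimension is less than $\nu^2$, and both claims follow. ∎

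### (7.4) Proof of Theorem 1.1

The count $\#(R^-,C)$ belongs to an instance with one line fewer, and an instance with a single row or column has exactly one table. So $\#(R,C)$ is a product of at most $\nu$ ratios $\varrho$. It suffices to compute each ratio within relative error $O(\delta)$, where $\delta=\gamma\epsilon/\nu$.

Let $T=\lceil S\nu^4/\delta\rceil$. As long as some row sum and some column sum both exceed $T$, we lower them together until one of them equals $T$. There are at most $\nu$ such steps, so by Lemma 7.2 they change $\ln\varrho$ by $O(\delta)$ in all.

Afterwards the total sum is at most $\nu T$. In both the numerator and the denominator of $\varrho$, all non-zero margins are at least $S$.

Let $S_0=\lceil\nu^5/\delta\rceil$. If $S\le S_0$, the total sum is polynomial in $\nu$ and $1/\delta$, and Section 7.1 applies to both counts.

If $S>S_0$, we treat each of the two counts as follows. We delete the zero row, if there is one. We multiply the margins by $S_0/S$ and round each of them up or down, so that the totals agree. The volume is homogeneous of known degree, so by Lemma 7.3 the new count determines the old one within relative error $O(\delta)$. The new total sum is polynomial in $\nu$ and $1/\delta$, and Section 7.1 applies again. ∎

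### (7.5) Proof of Corollary 1.2

For Part (1), multiply the margins by a large common integer and use Lemma 7.3.

For Part (2), let $(R_0,C_0)$ be the margins of the given matrix. The probability equals $\#(R-R_0,C-C_0)/\#(R,C)$. The numerator is $0$ if some margin is negative, and zero margins are deleted. ∎

## References

[AO17] N. Anari and S. Oveis Gharan, *A generalization of permanent inequalities and applications in counting and optimization*, STOC 2017.

[Ba09] A. Barvinok, *Asymptotic estimates for the number of contingency tables, integer flows, and volumes of transportation polytopes*, Int. Math. Res. Not. (2009).

[BH12] A. Barvinok and J. A. Hartigan, *An asymptotic formula for the number of non-negative integer matrices with prescribed row and column sums*, Trans. Amer. Math. Soc. 364 (2012).

[B+10] A. Barvinok, Z. Luria, A. Samorodnitsky and A. Yong, *An approximation algorithm for counting contingency tables*, Random Structures Algorithms 37 (2010).

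[BC96] E. A. Bender and E. R. Canfield, *Log-concavity and related properties of the cycle index polynomials*, J. Combin. Theory Ser. A 74 (1996).

[BMM22] S. Bobkov, A. Marsiglietti and J. Melbourne, *Concentration functions and entropy bounds for discrete log-concave distributions*, Combin. Probab. Comput. 31 (2022).

[BLP23] P. Brändén, J. Leake and I. Pak, *Lower bounds for contingency tables via Lorentzian polynomials*, Israel J. Math. 253 (2023).

[B+19] S. Bravyi et al., *Simulation of quantum circuits by low-rank stabilizer decompositions*, Quantum 3 (2019).

[CL26] X. Chen and K. Liu, *An FPRAS for counting common bases of two matroids*, arXiv:2610.06724.

[CD03] M. Cryan and M. Dyer, *A polynomial-time algorithm to approximately count contingency tables when the number of rows is constant*, J. Comput. System Sci. 67 (2003).

[DLP20] S. Dittmer, H. Lyu and I. Pak, *Phase transition in random contingency tables with non-uniform margins*, Trans. Amer. Math. Soc. 373 (2020).

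[Du83] P. Duren, *Univalent Functions*, Springer, 1983, Chapter 5.

[DKM97] M. Dyer, R. Kannan and J. Mount, *Sampling contingency tables*, Random Structures Algorithms 10 (1997).

[G+11] P. Gopalan, A. Klivans, R. Meka, D. Štefankovič, S. Vempala and E. Vigoda, *An FPTAS for #knapsack and related counting problems*, FOCS 2011.

[Gu08] L. Gurvits, *Van der Waerden/Schrijver–Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all*, Electron. J. Combin. 15 (2008).

[Jo92] L. K. Jones, *A simple lemma on greedy approximation in Hilbert space and convergence rates for projection pursuit regression and neural network training*, Ann. Statist. 20 (1992).

[LY26] J. Leake and M. Mohammadi Yekta, *Log-concavity and approximate counting for totally unimodular polytopes*, arXiv:2609.39917.

[LM26] C. Liu and B. Meng, *A complexity dichotomy for counting matrices with prescribed margins*, arXiv:2612.34544. This paper also reports an independent proof of unary hardness by G. Panova.

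[Ma95] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[MA23] J. Marshall and N. Anand, *Simulation of quantum optics by coherent state decomposition*, arXiv:2305.17099.

[OA26] OpenAI, *An FPRAS for cell-bounded contingency tables*, preprint, September 2026, github.com/openai/math.

[SV19] D. Straszak and N. K. Vishnoi, *Belief propagation, Bethe approximation and polynomials*, IEEE Trans. Inform. Theory 65 (2019).
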